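\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\dH}{\mathsf{d}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\MI}{\mathrm{I}}
\newcommand{\Id}{\mathrm{Id}}

\title{Maximal Bounds for Rough Curves and Diffuse Patterns}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a convex arc whose curvature measure is doubling.  We prove
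that the maximal operator over dilates of $\Gamma$ is bounded on $L^p(\R^2)$
for large $p$.  This extends Bourgain's circular maximal theorem to curves
whose curvature may vanish almost everywhere.  Doubling is necessary and
sufficient for such a bound to hold uniformly over affinely normalized subarcs.
For these arcs, and for every self-affine set not contained in a hyperplane,
copies around $N$ lattice centers meet at least $cN/(\log N)^C$ lattice cells.
For some Cantor sets the logarithm is needed.  The lower bounds come from an
$L^q$ estimate for projections, which we prove with Fisher information.
\end{abstract}

\maketitle

\section{Introduction}

Fix a bounded pattern $T\subset\R^n$.  A \emph{copy of $T$ around $x$} is a set
$x+rT$ with $r>0$.  Suppose that $B$ contains a copy around each point of $S$.
If $T$ is a circle and $S$ has positive area, then $B$ has positive area
\cite{Bourgain1986,Marstrand1987}.  If $T$ is the boundary of a square, then
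$B$ can have dimension $1$ even when $S=\R^2$ \cite{KNS2018}.  We ask which
feature of the circle accounts for the difference.

Let $U$ be a compact interval, let $\varphi\colon U\to\R$ be strictly convex
and $C^1$, and put $\gamma(\tau)=(\tau,\varphi(\tau))$.  The curvature measure
is given by $\kappa([a,b])=\varphi'(b)-\varphi'(a)$.  It is \emph{$Q$-doubling}
if $\kappa(I)\leq Q\kappa(I')$ for all adjacent intervals $I,I'\subset U$ of
equal length.  Such a measure can be singular \cite{BeurlingAhlfors1956}, in
which case $\varphi''=0$ almost everywhere.  For continuous $f$, set
\[
 M_\varphi f(x)=\sup_{r>0}\frac1{|U|}\int_U|f(x+r\gamma(\tau))|\,d\tau.
\]
For an interval $I\subset U$ with left endpoint $a$, define the normalized
subarc
\[
 \varphi_I(u)=2+
 \frac{\varphi(a+u|I|)-\varphi(a)-u|I|\varphi'(a)}{|I|\,\kappa(I)},
 \qquad 0\leq u\leq1.
\]
The constant $2$ keeps its tangent lines away from the origin.

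\begin{theorem}\label{thm:curves}
If $\kappa$ is $Q$-doubling, then $M_\varphi$ is bounded on $L^p(\R^2)$ for
every $p>p(Q)$, where $p(Q)<\infty$.  Hence no null set contains a copy of
$\gamma(U)$ around each point of a set of positive area.  Moreover,
\[
 \sup_{I\subset U}\|M_{\varphi_I}\|_{L^p\to L^p}<\infty
\]
for some $p<\infty$ if and only if $\kappa$ is doubling.
\end{theorem}

Bourgain proved the maximal bound, with $p>2$, for smooth curves of nonzero
curvature \cite{Bourgain1986}.  Iosevich treated smooth curves of finite type
\cite{Iosevich1994}.  Theorem~\ref{thm:curves} needs no second derivative.  A
failure of doubling means that the normalized subarcs have a limit containing
a segment.  Thus a flat side, seen in a limit, is the only obstruction to a
uniform bound.

The argument also applies to fractal patterns.  In
Section~\ref{sec:diffuse} we define \emph{diffuse} measures and sets.  Roughly,
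each small piece must stay away from hyperplanes after an affine rescaling.
Examples are the arcs above, uniformly perfect subsets of $\R$, and self-affine
sets not contained in a hyperplane.

Let $F_T(N)$ be the least size of a set $B\subset\Z^n$ for which there are $N$
centers $x\in\Z^n$ and radii $r_x\in\N=\{1,2,\ldots\}$ with
\[
 \lfloor x+r_xt\rfloor\in B\qquad(t\in T).
\]
The floor is taken in each coordinate.  Using a single radius shows that
$F_T(N)\leq C_TN$.

\begin{theorem}\label{thm:lattice}
For each diffuse set $T\subset\R^n$, there are $c,C>0$ such that
\[
 F_T(N)\geq\frac{cN}{(\log N)^C}\qquad(N\geq2).
\]
For each $\alpha>0$, there is a self-similar Cantor set $T\subset\R$ with
$F_T(N)=O\bigl(N/(\log N)^\alpha\bigr)$.
\end{theorem}

For the $k$-skeleton of the cube $[-1,1]^n$, Menezes showed that $F_T(N)$ has
order $N^{1-(n-k)/(2n^2)}$ \cite{Menezes2026}, completing work of Keleti, Nagy,
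and Shmerkin \cite{KNS2018} and of Thornton \cite{Thornton2017}.  So skeletons
save a power of $N$, while diffuse patterns save at most a power of $\log N$.

Both theorems rest on one estimate.  Write $\pi_t(x,r)=x+rt$.  For a measure
$\mu$ on $\R^{n+1}$, let $\|\mu\|$ be its mass, and set
\[
 \Lambda_a=2^{an}\sup_z\mu\bigl(B(z,2^{-a})\bigr).
\]
A measure with no density has $L^q$ norm $\infty$.

\begin{theorem}\label{thm:projection}
Let $\nu$ be a $\beta$-diffuse measure on $\R^n$.  There are
$q=q(n,\beta)\in(1,2]$ and $C>0$ such that
\[
 \int\|\pi_t\mu\|_q^q\,d\nu(t)
 \leq C\|\mu\|\sum_{a=0}^\infty(a+1)^4\Lambda_a^{q-1}
\]
for every finite measure $\mu$ on $\R^n\times[0,3]$.
\end{theorem}

The closest earlier result is due to Cohen, Shmerkin, Wang, and Zakharov
\cite[Theorems~1.1 and~1.2]{CSWZ2026}.  They prove Marstrand's dimension
formula for uniformly perfect measures of directions in the plane, and a
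version for Grassmannians.  For smooth nondegenerate curves of directions, the
dimension formula is due to Gan, Guo, and Wang \cite{GanGuoWang2024}, and the
positive-measure statement in general dimension to Jeon and Oh
\cite{JeonOh2026}.  Theorem~\ref{thm:projection} gives an $L^q$ bound, and at
the critical dimension it loses only a power of the logarithm of the scale.

For the proof, suppose that a random point $b$ can be written as $x+rt$ in two
ways, once with $r$ near $0$ and once with $r$ near $1$.  Suppose also that $t$
is nearly independent of $(x,r)$ in each representation.  The first one says
that the law of $b$ ignores the next digit of $t$.  The second says that this
digit translates the law.  So the law is nearly translation invariant at each
scale.  The errors are bounded by Fisher information and can be absorbed into
the entropy that we are estimating.  Duality turns this into a bilinear $L^q$
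bound, and a broad--narrow argument gives Theorem~\ref{thm:projection}.  On a
curve, averaging along tangent lines gains a power of the frequency, which
beats the logarithm.  A digit construction gives the upper bound in
Theorem~\ref{thm:lattice}.

\section{Diffuse measures}\label{sec:diffuse}

Fix $0<\beta<1/2$.  Take a rooted tree in which every node has a child, and
assign to the children of each node probabilities that are at least $\beta$ and
sum to $1$.  Let $\omega=(\omega_0,\omega_1,\ldots)$ be the resulting random
path from the root, and let $\PP$ be its law.  Let $t=t(\omega)\in\R^n$ be
bounded and measurable.  For a node $w$, write $\E_w$ for expectation under
$\PP$ given that the path visits $w$, and put $t_w=\E_wt$.

The law $\nu$ of $t$ is \emph{$\beta$-diffuse} if there are invertible matrices
$A_w$ with the following properties.
\begin{enumerate}
\item[(D1)] If $w'$ is a child of $w$, the singular values of $A_w^{-1}A_{w'}$
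lie in $[\beta,1/2]$.
\item[(D2)] On every path through $w$, we have $|A_w^{-1}(t-t_w)|\leq1/\beta$.
\item[(D3)] For every unit vector $\xi$, we have
$\E_w\langle\xi,A_w^{-1}(t-t_w)\rangle^2\geq\beta$.
\end{enumerate}
A set is \emph{diffuse} if it contains all values of such a map $t$.  These
conditions are preserved by invertible linear maps.

\begin{lemma}[Convex arcs]\label{lem:arcs}
If $\kappa$ is $Q$-doubling, then the image under $\gamma$ of the uniform
measure on $U$ is $\beta$-diffuse, with $\beta$ depending only on $Q$.
\end{lemma}

\begin{proof}
The root is $U$, and the children of an interval are its four quarters, each
with probability $1/4$.  If $I$ has left endpoint $a$, set
\[
 A_I=|I|\begin{pmatrix}1&0\\ \varphi'(a)&\kappa(I)\end{pmatrix}.
\]
Then
\[
 A_I^{-1}\bigl(\gamma(a+u|I|)-\gamma(a)\bigr)=(u,\varphi_I(u)-2)\in[0,1]^2,
\]
which gives (D2).  Put $c=(1+Q)^{-2}$.  Each quarter $I'$ of $I$ has
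$\kappa(I')\geq c\kappa(I)$, so
\[
 A_I^{-1}A_{I'}=\frac14\begin{pmatrix}1&0\\ s&s'\end{pmatrix},
 \qquad 0\leq s\leq1,\quad c\leq s'\leq1.
\]
This gives (D1).

For (D3), let $g(u)=\xi_1u+\xi_2\varphi_I(u)$.  The derivative $g'$ is
monotone.  If $|\xi_2|\leq1/4$, then $|g'|\geq1/2$ throughout.  Otherwise
$|g'(3/4)-g'(1/4)|\geq c/4$, so $|g'|\geq c/8$ on the first or the last quarter
of $[0,1]$.  In both cases the variance of $g$ is bounded below in terms of
$c$.
\end{proof}

A nonempty compact set $T\subset\R$ is \emph{uniformly perfect} if there is a
$c\in(0,1)$ such that, for all $x\in T$ and $0<s\leq1$, some $x'\in T$ has
$cs\leq|x-x'|\leq s$.  A nonempty compact set is \emph{self-affine} if it is
the union of its images under finitely many invertible affine contractions.

\begin{lemma}[Fractal patterns]\label{lem:fractals}
Uniformly perfect subsets of $\R$ are diffuse.  So are self-affine subsets of
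$\R^n$ that do not lie in a hyperplane.
\end{lemma}

\begin{proof}
In the first case, put $\rho=c/8$ and label a binary tree by points of $T$.  A
node of depth $j$ with label $x$ has one child labeled $x$ and one labeled by a
point at distance between $c\rho^j$ and $\rho^j$ from $x$.  Use equal
probabilities, let $t$ be the limit of the labels, and let $A_w=\rho^j$.  The
values of $t$ in the two subtrees are at least $c\rho^j/2$ and at most
$2\rho^j$ apart.  All three conditions follow.

In the second case, replace the maps by their compositions of a fixed length,
so that each linear part has norm at most $1/2$.  Choose the maps independently
and uniformly, and let $A_w$ be the linear part of the composition indexed by
$w$.  Given $w$, the vector $A_w^{-1}(t-t_w)$ has the law of $t-\E t$.  Its
support is a translate of $T$, so its covariance is positive definite.
\end{proof}

\begin{lemma}[Separated points]\label{lem:separated}
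If $T$ is diffuse, there is a $c\in(0,1)$ such that, for each $l\geq1$, the set
$T$ contains $2^l$ points at mutual distance at least $c^l$.
\end{lemma}

\begin{proof}
Choose $K$ with $8\cdot2^{-K}\leq\beta^{3/2}$.  By (D3), each node $w$ lies on
two paths whose values of $A_w^{-1}t$ are at least $\sqrt\beta$ apart.  Follow
them for $K$ further steps.  By (D1) and (D2), any continuation changes
$A_w^{-1}t$ by at most $2\cdot2^{-K}/\beta\leq\sqrt\beta/4$.  We obtain two
descendants of $w$ below which the values of $A_w^{-1}t$ stay $\sqrt\beta/2$
apart.  Repeat this $l$ times from the root, and use the lower bound in (D1).
\end{proof}

\section{Entropy lemmas}

We write $H$ for Shannon entropy, $h$ for differential entropy, $\MI$ for
mutual information, $\KL$ for relative entropy, and $\cL(X)$ for the law of
$X$.  Their basic properties are in \cite{CoverThomas2006}.  The letter $G$
denotes a standard Gaussian vector in $\R^n$, independent of all other data.
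The Fourier transform is unitary.

If $X$ has density $\psi^2$ with $\psi\geq0$, set $\cJ(X)=\|\nabla\psi\|_2^2$.
This is one quarter of the Fisher information.  Let $\cJ(X\mid Y)$ be the
average of $\cJ$ over the conditional laws.  Since $\cJ$ is convex in the law,
it does not increase when we drop a condition or add independent noise.  We
have $\cJ(RG)=n/(4R^2)$, and de Bruijn's identity reads
\begin{equation}\label{eq:debruijn}
 \frac{d}{ds}h(X+\sqrt s\,G)=2\cJ(X+\sqrt s\,G).
\end{equation}

Let $\dH(X,Y)$ be the Hellinger distance between the laws of $X$ and $Y$, that
is, the $L^2$ distance between the square roots of their densities.  It
satisfies the triangle inequality, and it does not increase when the same
random map is applied to both laws.  Also $\dH^2\leq\KL$.  Conversely, if $P'$
is a law on a finite set with all probabilities at least $\beta$, then
\begin{equation}\label{eq:reverse}
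 \KL(P\,\|\,P')\leq\sum_w\frac{(P(w)-P'(w))^2}{P'(w)}
 \leq\frac4\beta\,\dH(P,P')^2.
\end{equation}

\begin{lemma}[Small shifts]\label{lem:shift}
Let $v,v'\in\R^n$ be functions of $Y$ with $|v-v'|\leq s$.  Then
\[
 \dH\bigl((Y,X+v),(Y,X+v')\bigr)\leq s\,\cJ(X\mid Y)^{1/2}.
\]
\end{lemma}

\begin{proof}
Given $Y$, use
$\|\psi(\cdot-v)-\psi(\cdot-v')\|_2\leq|v-v'|\,\|\nabla\psi\|_2$.  Square and
average over $Y$.
\end{proof}

\begin{lemma}[Entropy gain]\label{lem:gain}
Let $X$ be a bounded vector plus an independent nondegenerate Gaussian, and let
$\psi^2$ be its density.  For $s>0$,
\[
 h(X+\sqrt s\,G)-h(X)
 \leq C_n\int\log(1+s|\xi|^2)\,|\widehat\psi(\xi)|^2\,d\xi.
\]
\end{lemma}

\begin{proof}
Fix $u>0$, and let $p$ be the density of $X+\sqrt u\,G$.  Let $G'$ be an
independent copy of $G$, and put $\psi_1=\psi(x-\sqrt u\,G)$ and
$\psi_2=\psi(x-\sqrt u\,G')$.  Then $p(x)=\E\psi_1^2$.  Since $\E G=0$,
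\[
 \nabla p(x)=-u^{-1/2}\,\E\bigl[G(\psi_1^2-\psi_2^2)\bigr].
\]
By Cauchy--Schwarz,
\[
 |\nabla p(x)|^2\leq4p(x)\,u^{-1}\,\E\bigl[|G|^2(\psi_1-\psi_2)^2\bigr].
\]
Divide by $4p(x)$, integrate in $x$, and apply Plancherel's theorem.  This
gives
\[
 \cJ(X+\sqrt u\,G)
 \leq C_n\int\min\{|\xi|^2,u^{-1}\}\,|\widehat\psi(\xi)|^2\,d\xi.
\]
Now use \eqref{eq:debruijn} and
$\int_0^s\min\{|\xi|^2,u^{-1}\}\,du\leq2\log(1+s|\xi|^2)$.
\end{proof}

\section{Two representations}

Fix a $\beta$-diffuse measure, with $A_w=\Id$ at the root.  In the next
proposition the path $\omega$ need not have law $\PP$.  The number $D$ measures
how far it is from being an independent sample of $\PP$.  The quantities $t_w$
and $A_w$ are still those of Section~\ref{sec:diffuse}.

\begin{proposition}\label{prop:two}
There are $\eta\in(0,1/4)$, $R\geq2$, and $C_1>0$, depending only on $n$ and
$\beta$, with the following property.  Let $\omega$ be a random path and $b$ a
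bounded random vector with $h(b\mid\omega)>-\infty$.  Suppose that for
$\sigma=0,1$ there is a random vector $z_\sigma=(x_\sigma,r_\sigma)$ such that
\[
 b=x_\sigma+r_\sigma t(\omega),\qquad
 |r_\sigma-\sigma|\leq\eta,\qquad
 \E\,\KL\bigl(\cL(\omega\mid z_\sigma)\,\|\,\PP\bigr)\leq D.
\]
Then
\[
 h(b+RG\mid\omega)-h(b\mid\omega)\leq C_1(1+D).
\]
\end{proposition}

\begin{proof}
We choose $R$ large and $\eta$ small at the end, with $\eta^2\leq\beta^3/2$.
Let $K$ be the least integer with $2^{-K}\leq\eta$.  In this proof $C$ depends
only on $n$ and $\beta$, and not on $R$, $\eta$, or $K$.

Write $t_j$ and $A_j$ for the values at the node $\omega_j$.  Note that
$\omega_j$ determines all earlier nodes.  Put
\[
 \theta_j=A_j^{-1}(t-t_j),\qquad \vartheta_j=A_j^{-1}(t_{j+K}-t_j).
\]
By (D1) and (D2), both have length at most $1/\beta$, and
$|\theta_j-\vartheta_j|\leq\eta/\beta$.  Set
\[
 O_j=b+RA_jG,\qquad
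 X_j=A_j^{-1}O_j,\qquad
 V_j^\sigma=A_j^{-1}(x_\sigma+r_\sigma t_j)+RG.
\]
Thus $X_j=V_j^\sigma+r_\sigma\theta_j$.  Fix $m\geq1$, and let
\[
 \Xi=h(O_0\mid\omega)-h(O_m\mid\omega).
\]
This number is finite and nonnegative.  We bound it independently of $m$.

\smallskip
\emph{Step 1: Fisher information.}
Let $Y$ be a function of $(z_0,z_1)$ with finitely many values.  Given
$(\omega,Y)$, condition (D1) shows that $X_j$ has the law of $A_j^{-1}O_{j+1}$
plus an independent Gaussian of covariance at least $\frac34R^2\Id$.  By
\eqref{eq:debruijn} and the monotonicity of $\cJ$,
\[
 \tfrac32R^2\cJ(X_j\mid\omega,Y)
 \leq h(O_j\mid\omega,Y)-h(O_{j+1}\mid\omega,Y).
\]
The sum of the right sides over $j<m$ is at most $\Xi+H(Y)$.  Also
$\cJ(X_m\mid\omega,Y)\leq n/(4R^2)$.  Hence
\begin{equation}\label{eq:fisher}
 \sum_{j=0}^m\cJ(X_j\mid\omega,Y)\leq CR^{-2}\bigl(1+\Xi+H(Y)\bigr).
\end{equation}

\smallskip
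\emph{Step 2: removing the radius.}
Fix $\sigma$.  Let $\rho_0=0$, and for $a\geq1$ let $\rho_a$ be a multiple of
$\eta2^{-a}$ nearest to $r_\sigma-\sigma$.  Put $Y_a=(\rho_{a-1},\rho_a)$.  Then
$H(Y_a)\leq Ca$ and $|\rho_a-\rho_{a-1}|\leq C\eta2^{-a}$.  Consider the
sequence
\[
 X_j-\sigma\vartheta_j,\qquad
 X_j-(\sigma+\rho_0)\theta_j,\qquad
 X_j-(\sigma+\rho_1)\theta_j,\qquad\ldots
\]
Paired with $\omega$, its terms tend to $(\omega,V_j^\sigma)$ in Hellinger
distance.  This follows from Lemma~\ref{lem:shift} with
$Y=(\omega,z_\sigma)$.  Apply the same lemma to consecutive terms, first with
$Y=\omega$ and then with $Y=(\omega,Y_a)$.  We get
\begin{multline*}
 \dH\bigl((\omega,X_j-\sigma\vartheta_j),(\omega,V_j^\sigma)\bigr)\\
 \leq C\eta\,\cJ(X_j\mid\omega)^{1/2}
 +C\eta\sum_{a\geq1}2^{-a}\cJ(X_j\mid\omega,Y_a)^{1/2}.
\end{multline*}
By \eqref{eq:fisher} and Minkowski's inequality, the squares of these distances
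have sum at most $C\eta^2R^{-2}(1+\Xi)$ over $0\leq j\leq m$.

For a given $j$, let $\omega'$ follow $\omega$ up to $\omega_j$ and then
continue according to $\PP$, using fresh randomness.  Put
\[
 D_i=\E\,\KL\bigl(\cL(\omega_{i+1}\mid z_\sigma,\omega_i)
 \,\|\,\PP(\,\cdot\mid\omega_i)\bigr).
\]
The chain rule gives $\sum_iD_i\leq D$.  It also shows that the relative
entropy of $(z_\sigma,\omega_{j+K})$ with respect to
$(z_\sigma,\omega'_{j+K})$ is $D_j+\cdots+D_{j+K-1}$.  Since $V_j^\sigma$ is a
function of $(z_\sigma,\omega_j,G)$,
\[
 \dH\bigl((\omega_{j+K},V_j^\sigma),(\omega'_{j+K},V_j^\sigma)\bigr)^2
 \leq D_j+\cdots+D_{j+K-1}.
\]
Therefore the numbers
\[
 \varepsilon_j=\max_{\sigma=0,1}
 \dH\bigl((\omega_{j+K},X_j-\sigma\vartheta_j),(\omega'_{j+K},V_j^\sigma)\bigr)
\]
satisfy
\begin{equation}\label{eq:errors}
 \sum_{j=0}^m\varepsilon_j^2\leq C\eta^2R^{-2}(1+\Xi)+CKD.
\end{equation}

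\smallskip
\emph{Step 3: translation invariance.}
Let $\psi^2$, $\psi_0^2$, and $\psi_1^2$ be the densities of $X_j$, $V_j^0$,
and $V_j^1$ given $\omega_j$.  Let $\vartheta'$ be the value of $\vartheta_j$ on
the path $\omega'$.  The case $\sigma=0$ in the definition of $\varepsilon_j$
gives
\begin{equation}\label{eq:psi0}
 \E\|\psi-\psi_0\|_2^2\leq\varepsilon_j^2.
\end{equation}
In the case $\sigma=1$, translate the second entry of each pair by the vector
$\vartheta_j$ that its first entry determines.  It follows that both
$(\omega'_{j+K},V_j^0)$ and $(\omega'_{j+K},V_j^1+\vartheta')$ are within
$\varepsilon_j$ of $(\omega_{j+K},X_j)$.  Hence
\[
 \E\|\psi_0-\psi_1(\cdot-\vartheta')\|_2^2\leq4\varepsilon_j^2.
\]
Let $\vartheta''$ be an independent copy of $\vartheta'$ given $\omega_j$.  The
last two estimates give
$\E\|\psi(\cdot+\vartheta')-\psi_1\|_2^2\leq9\varepsilon_j^2$, and so
\[
 \E\|\psi(\cdot+\vartheta')-\psi(\cdot+\vartheta'')\|_2^2
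 \leq36\varepsilon_j^2.
\]

Under $\PP$, the vector $\vartheta_j$ is the conditional mean of $\theta_j$
given $\omega_{j+K}$.  By (D3), the variance of $\langle\xi,\vartheta'\rangle$
given $\omega_j$ is therefore at least
$(\beta-\eta^2/\beta^2)|\xi|^2\geq\beta|\xi|^2/2$.  If $|\xi|\leq\beta$, then
$u=\langle\xi,\vartheta'-\vartheta''\rangle$ has $|u|\leq2$, so
$|e^{iu}-1|^2\geq u^2/2$.  Plancherel's theorem now gives
\begin{equation}\label{eq:low}
 \E\int_{|\xi|\leq\beta}|\xi|^2|\widehat\psi(\xi)|^2\,d\xi
 \leq C\varepsilon_j^2.
\end{equation}

\smallskip
\emph{Step 4: one scale.}
Let $j\geq1$.  Given $\omega_j$, the vector $A_j^{-1}O_{j-1}$ has the law of
$X_j$ plus an independent Gaussian of covariance at most $R^2\beta^{-2}\Id$.
Apply Lemma~\ref{lem:gain} with $s=R^2\beta^{-2}$.  For $|\xi|\leq\beta$, use
$\log(1+s|\xi|^2)\leq s|\xi|^2$ and \eqref{eq:low}.  For $|\xi|>\beta$, use
$\log(1+s|\xi|^2)\leq C(\log R)|\xi|^2$.  Since
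$\E\|\nabla\psi\|_2^2=\cJ(X_j\mid\omega_j)\leq\cJ(X_j\mid\omega)$, we obtain
\begin{equation}\label{eq:noise}
 h(O_{j-1}\mid\omega_j)-h(O_j\mid\omega_j)
 \leq CR^2\varepsilon_j^2+C(\log R)\,\cJ(X_j\mid\omega).
\end{equation}

We also need the cost of revealing one more node.  Let $j\geq0$.  By the
definition of $\varepsilon_j$ and by \eqref{eq:psi0}, both
$(\omega_{j+1},X_j)$ and $(\omega'_{j+1},X_j)$ are within $\varepsilon_j$ of
$(\omega'_{j+1},V_j^0)$.  Apply \eqref{eq:reverse} given $(\omega_j,X_j)$.  This
yields
\begin{equation}\label{eq:digit}
\begin{aligned}
 h(O_j\mid\omega_j)-h(O_j\mid\omega_{j+1})
 &=\MI(X_j;\omega_{j+1}\mid\omega_j)\\
 &\leq\E\,\KL\bigl(\cL(\omega_{j+1}\mid\omega_j,X_j)
 \,\|\,\PP(\,\cdot\mid\omega_j)\bigr)
 \leq C\varepsilon_j^2.
\end{aligned}
\end{equation}

\smallskip
\emph{Step 5: absorption.}
Sum \eqref{eq:noise} over $1\leq j\leq m$ and \eqref{eq:digit} over
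$0\leq j<m$.  The left sides telescope.  By \eqref{eq:fisher} and
\eqref{eq:errors},
\[
 h(O_0)-h(O_m\mid\omega_m)
 \leq C\bigl(\eta^2+R^{-2}\log R\bigr)(1+\Xi)+CR^2KD.
\]
We have $h(O_0\mid\omega)\leq h(O_0)$.  Moreover,
\begin{align*}
 h(O_m\mid\omega_m)-h(O_m\mid\omega)
 &=\MI(X_m;\omega\mid\omega_m)\\
 &\leq\MI(z_0;\omega\mid\omega_m)+\MI(X_m;\omega\mid z_0,\omega_m)
 \leq D+C.
\end{align*}
The last step holds because, given $(z_0,\omega_m)$, the vector $X_m$ is a
constant plus $r_0\theta_m+RG$, and $|r_0\theta_m|\leq1/\beta$.  Thus
\[
 \Xi\leq C\bigl(\eta^2+R^{-2}\log R\bigr)(1+\Xi)+CR^2KD+D+C.
\]
Choose $R$ and $\eta$ so that the coefficient of $1+\Xi$ is at most $1/2$.  Then
$\Xi\leq C_1(1+D)$.

Finally, let $m\to\infty$.  Given $\omega$, the vectors $O_m$ tend to $b$ in
$L^2$.  Relative entropy with respect to a Gaussian is lower semicontinuous,
and the entropies of the $O_m$ are uniformly bounded above.  By Fatou's lemma,
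$\limsup_mh(O_m\mid\omega)\leq h(b\mid\omega)$.  The proposition follows.
\end{proof}

\section{The projection bound}

A linear change of the variable $x$ alters both sides of
Theorem~\ref{thm:projection} by bounded factors.  So we continue to assume that
$A_w=\Id$ at the root.  Take $\eta$, $R$, and $C_1$ from
Proposition~\ref{prop:two}, and set
\[
 q=1+\frac1{1+C_1}.
\]
From now on, $C$ may also depend on $\sup|t|$.

\begin{lemma}[Bilinear bound]\label{lem:bilinear}
For $\sigma=0,1$, let $\mu_\sigma$ have a bounded, compactly supported density
$f_\sigma$ on $\R^n\times[\sigma-\eta,\sigma+\eta]$.  Let $p_t^\sigma$ be the
density of $\pi_t\mu_\sigma$.  Put $\mu=\mu_0+\mu_1$ and
$\Lambda=\sup_z\mu(B(z,1))$.  Then
\[
 \iint\min\{p_t^0(u),p_t^1(u)\}^q\,du\,d\nu(t)\leq C\|\mu\|\Lambda^{q-1}.
\]
\end{lemma}

\begin{proof}
By homogeneity, assume $\|\mu\|=1$.  Let $Z$ be the left side, and assume
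$Z>0$.  Put $g(\omega,u)=\min\{p_t^0(u),p_t^1(u)\}$, where $t=t(\omega)$.  Let
$(\omega,b)$ have density $g^q/Z$ with respect to $\PP\times du$.  Set
\[
 \ell=\E\log g(\omega,b),\qquad D=(q-1)\ell-\log Z.
\]
Both are finite, because $g$ is bounded and $u$ ranges over a bounded set.

Given $(\omega,b)$, choose $r_\sigma$ with density
$f_\sigma(b-rt,r)/p_t^\sigma(b)$, and put $x_\sigma=b-r_\sigma t$.  With respect
to $\PP\times\mu_\sigma$, the pair $(\omega,z_\sigma)$ has density
$g^q/(Zp_t^\sigma)\leq g^{q-1}/Z$, evaluated at $u=\pi_tz_\sigma$.  Since
$\mu_\sigma\leq\mu$,
\begin{equation}\label{eq:defect}
 0\leq\KL\bigl(\cL(\omega,z_\sigma)\,\|\,\PP\times\mu\bigr)\leq D.
\end{equation}
By the chain rule, the hypothesis on $D$ in Proposition~\ref{prop:two} holds,
and $\KL(\cL(\omega)\,\|\,\PP)\leq D$.  Therefore
\[
 -h(b\mid\omega)=\E\log\frac{g^q}Z-\KL\bigl(\cL(\omega)\,\|\,\PP\bigr)
 \geq(\ell+D)-D=\ell.
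\]

Under $\PP\times\mu$, the density of $x+rt+RG$ given $\omega$ is at most
$C\Lambda$.  So \eqref{eq:defect} and data processing give
\[
 -h(b+RG\mid\omega)\leq\log(C\Lambda)+D.
\]
Proposition~\ref{prop:two} now yields $\ell\leq\log(C\Lambda)+C_1+(1+C_1)D$.  By
the choice of $q$,
\[
 \log Z=(q-1)\ell-D\leq(q-1)\bigl(\log(C\Lambda)+C_1\bigr).\qedhere
\]
\end{proof}

Fix an integer $L\geq8/\eta$.  Let $\mathcal P_a$ be the set of pairs $(I,I')$
of intervals from the grid of mesh $2^{-a}/L$ whose centers are at distance
between $2^{-a-3}$ and $2^{1-a}$.

\begin{lemma}[Two heavy intervals]\label{lem:broad}
Let $\rho$ be a nonatomic measure on $[0,1]$ of mass $P\in(0,\infty)$.  For
some $a\geq0$ and some $(I,I')\in\mathcal P_a$,
\[
 \min\{\rho(I),\rho(I')\}\geq\frac{P}{(L+2)(a+3)^2}.
\]
\end{lemma}

\begin{proof}
Let $a$ be the largest integer $a\geq0$ for which some interval $J$ of length
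$2^{-a}$ has $\rho(J)\geq P\bigl(\frac12+\frac1{a+2}\bigr)$.  It exists because
$a=0$ qualifies and $\rho$ has no atoms.  At most $L+2$ grid intervals meet
$J$.  Let $I$ be the heaviest, so that $\rho(I)\geq P/(2L+4)$.  Let $J'$ have
the same center as $I$ and length $2^{-a-1}$.  By the maximality of $a$,
\[
 \rho(J\setminus J')\geq\frac P{a+2}-\frac P{a+3}\geq\frac P{(a+3)^2}.
\]
Let $I'$ be the heaviest grid interval that meets $J\setminus J'$.  Then
$(I,I')\in\mathcal P_a$, and the bound holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:projection}]
Translating $\mu$ in the variable $r$ only translates each $\pi_t\mu$.  After
cutting $\mu$ into six parts, we may thus assume that $r\in[1/4,3/4]$.
Restriction and mollification do not increase $\Lambda_a$, and the $L^q$ norm is
lower semicontinuous under weak convergence.  By Fatou's lemma, it suffices to
treat measures with a bounded, compactly supported density $f$ on
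$\R^n\times[0,1]$.

Let $p_{t,I}(u)=\int_If(u-rt,r)\,dr$, and let $p_t=p_{t,[0,1]}$ be the density
of $\pi_t\mu$.  Apply Lemma~\ref{lem:broad} to $f(u-rt,r)\,dr$.  Since
$q\leq2$,
\[
 p_t(u)^q\leq C\sum_{a\geq0}(a+1)^4
 \sum_{(I,I')\in\mathcal P_a}\min\{p_{t,I}(u),p_{t,I'}(u)\}^q.
\]

Fix $(I,I')\in\mathcal P_a$, and let $d$ be the distance between the centers.
Both intervals have length at most $\eta d$.  Translate the smaller center to
$0$, and dilate $\R^{n+1}$ by $1/d$.  Lemma~\ref{lem:bilinear} then applies.
After we undo the dilation, it gives
\[
 \iint\min\{p_{t,I},p_{t,I'}\}^q\,du\,d\nu
 \leq C\mu\bigl(\R^n\times(I\cup I')\bigr)
 \Bigl(d^{-n}\sup_z\mu(B(z,d))\Bigr)^{q-1}.
\]
The last factor is at most $C\Lambda_a^{q-1}$.  Each grid interval belongs to at
most $CL$ pairs in $\mathcal P_a$.  Sum over the pairs and then over $a$.
\end{proof}

\section{The lower bound}

Let $\nu$ be $\beta$-diffuse, and let $p_0=q/(q-1)$.  For $0<\delta\leq1/2$, let
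$w_\delta$ be the probability density on $\R^n$ proportional to
$(1+|u|/\delta)^{-n-1}$.  For a measurable family of functions $f=(f_t)$, set
\[
 \cN_\delta f(x)=\sup_{0\leq r\leq2}\int(|f_t|*w_\delta)(x+rt)\,d\nu(t).
\]
In the next section it will matter that the function may depend on $t$.

\begin{proposition}\label{prop:maximal}
For $p_0<p<\infty$,
\[
 \|\cN_\delta f\|_p
 \leq C_p\Bigl(\log\frac1\delta\Bigr)^5
 \Bigl(\int\|f_t\|_p^p\,d\nu(t)\Bigr)^{1/p}.
\]
\end{proposition}

\begin{proof}
Let $s>0$, and let $S$ be a subset of $\{\cN_\delta f>s\}$ of finite measure.
For $x\in S$, choose measurably a rational radius $r_x\in[0,2]$ at which the
integral exceeds $s$.  Let $\mu$ be the image of
\[
 1_S(x)\,dx\times w_\delta(u)\,du\times1_{[0,1]}(v)\,dv
\]
under the map $(x,u,v)\mapsto(x-u,r_x+\delta v)$.  Then $\|\mu\|=|S|$.  If the
image lies in a given ball of radius $\rho$ and $u$ is fixed, then $x$ lies in a
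ball of radius $\rho$, and for each $x$ the variable $v$ lies in an interval of
length $2\rho/\delta$.  Hence
\[
 \Lambda_a\leq C\min\{1,2^{-a}/\delta\},\qquad
 \sum_a(a+1)^4\Lambda_a^{q-1}\leq C\Bigl(\log\frac1\delta\Bigr)^5.
\]

A shift by $\delta vt$ changes $w_\delta$ by a bounded factor.  H\"older's
inequality and Theorem~\ref{thm:projection} therefore give
\[
 s|S|\leq C\iint|f_t|\,d(\pi_t\mu)\,d\nu(t)
 \leq C\|f\|_{L^{p_0}(\nu\times dx)}
 \Bigl(|S|\Bigl(\log\frac1\delta\Bigr)^5\Bigr)^{1/q}.
\]
So $\cN_\delta$ has weak type $(p_0,p_0)$ with constant
$C(\log(1/\delta))^5$.  It is a contraction on $L^\infty$.  The Marcinkiewicz
theorem finishes the proof.
\end{proof}

\begin{proposition}\label{prop:lower}
If $T$ is diffuse, then $F_T(N)\geq cN/(\log N)^C$ for all $N\geq2$.
\end{proposition}

\begin{proof}
Let $B$, a set $S$ of $N$ centers, and radii $r_x$ be as in the definition of
$F_T(N)$.  By Lemma~\ref{lem:separated}, there is a $\delta$ with
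$N^{-C}\leq\delta\leq1/2$ such that $T$ contains $N$ points at mutual distance
more than $\sqrt n\,\delta$.

Suppose first that some $r_x\geq1/\delta$.  The images of these points in
$x+r_xT$ lie in different unit cells, so $|B|\geq N$.

Suppose instead that every $r_x<1/\delta$.  For all $t$, let $f_t$ be the
indicator of $E=\delta(B+[-1,3]^n)$.  If $x\in S$ and
$x'\in\delta(x+[0,1]^n)$, then $E$ contains the ball of radius $\delta$ around
$x'+\delta r_xt$ for every $t\in T$.  Thus $\cN_\delta f\geq c$ on a set of
measure $N\delta^n$.  Proposition~\ref{prop:maximal}, with $p=2p_0$, gives
\[
 N\delta^n\leq C\Bigl(\log\frac1\delta\Bigr)^{5p}|E|
 \leq C(\log N)^{5p}\,|B|\,\delta^n.\qedhere
\]
\end{proof}

\section{Convex curves}

Assume that $\kappa$ is $Q$-doubling.  The norm of $M_\varphi$ is unchanged by
invertible linear maps of the plane.  After such a map and a change of
parameter, the curve is
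\[
 \gamma(\tau)=\gamma(0)+(\tau,\zeta(\tau)),\qquad 0\leq\tau\leq1,
\]
where $\zeta(0)=\zeta'(0)=0$ and $\zeta'(1)=1$.  We write $\kappa$ for the
curvature measure of $\zeta$.  Take $p_0$ from Lemma~\ref{lem:arcs} and
Proposition~\ref{prop:maximal}, and put $p(Q)=\max\{p_0,7\}$.  Constants in this
section depend only on $Q$, $p$, and an upper bound for $|\gamma(0)|$.

Set
\[
 \cA_rf(x)=\int_0^1f(x+r\gamma(\tau))\,d\tau.
\]
Let $P_j$ be the usual smooth Littlewood--Paley projection to frequencies
$2^{j-1}\leq|\xi|\leq2^{j+1}$.

\begin{lemma}[One frequency]\label{lem:frequency}
Let $p(Q)<p<\infty$.  There is a $c>0$ such that
\[
 \Bigl\|\sup_{1\leq r\leq2}|\cA_rP_jf|\Bigr\|_p\leq C2^{-cj}\|f\|_p
 \qquad(j\geq1).
\]
\end{lemma}

\begin{proof}
Put $\lambda=2^j$, $\ell=\lambda^{-2/3}$, and $g=P_jf$.  Average $g$ along the
tangent direction at $\tau$:
\[
 g_\tau(x)=\int_0^1g(x+u\ell\gamma'(\tau))\,du.
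\]
Let
\[
 \mathcal Ef(x)=\sup_{1\leq r\leq2}
 \Bigl|\cA_rg(x)-\int_0^1g_\tau(x+r\gamma(\tau))\,d\tau\Bigr|.
\]

We first bound this error.  With $v=u\ell/r\in[0,\ell]$, the second term
evaluates $g$ at $x+r(\gamma(\tau)+v\gamma'(\tau))$.  Now
\[
 \int_0^{1-v}|\gamma(\tau)+v\gamma'(\tau)-\gamma(\tau+v)|\,d\tau
 \leq v\int_0^{1-v}\kappa([\tau,\tau+v])\,d\tau\leq v^2.
\]
The two parameter intervals of length $v$ that remain contribute at most
$2\ell\|g\|_\infty$.  Therefore
\[
 \|\mathcal Ef\|_\infty\leq2\ell^2\|\nabla g\|_\infty+2\ell\|g\|_\infty
 \leq C\lambda^{-1/3}\|f\|_\infty.
\]
Every bounded translate of the kernel of $P_j$ is at most
$C\lambda^2(1+|y|)^{-3}$ in modulus, so
$\|\mathcal Ef\|_1\leq C\lambda^2\|f\|_1$.  Since $p>7$, interpolation gives
$\|\mathcal Ef\|_p\leq C\lambda^{-c}\|f\|_p$.

Next we show that $g_\tau$ is small for most $\tau$.  It is obtained from $g$ by
a multiplier of modulus at most
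$\min\{1,2/(\ell|\langle\xi,\gamma'(\tau)\rangle|)\}$.  Fix $\xi$ with
$\lambda/2\leq|\xi|\leq2\lambda$, and let
\[
 J=\{\tau:|\xi_1+\xi_2\zeta'(\tau)|\leq\lambda^{5/6}\}.
\]
Outside $J$, the multiplier is at most $2\lambda^{-1/6}$.  The set $J$ is an
interval.  If it is nonempty and $\lambda$ is large, then $|\xi_2|\geq c\lambda$,
so $\kappa(J)\leq C\lambda^{-1/6}$.  On the other hand, $J$ contains a dyadic
interval of length at least $|J|/4$.  Doubling gives
\[
 \kappa(J)\geq(|J|/4)^{\log_2(1+Q)}.
\]
Hence $|J|\leq C\lambda^{-c}$.  By Plancherel's theorem,
$\int_0^1\|g_\tau\|_2^2\,d\tau\leq C\lambda^{-c}\|f\|_2^2$.  Interpolation with
the trivial $L^\infty$ bound gives
\[
 \int_0^1\|g_\tau\|_p^p\,d\tau\leq C\lambda^{-c}\|f\|_p^p.
\]

Each $g_\tau$ has Fourier support in $B(0,2\lambda)$, so
$|g_\tau|\leq C|g_\tau|*w_{1/\lambda}$.  Apply Proposition~\ref{prop:maximal}
with $\delta=1/\lambda$ and $f_{\gamma(\tau)}=g_\tau$.  We obtain
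\[
 \Bigl\|\sup_{1\leq r\leq2}\int_0^1|g_\tau(x+r\gamma(\tau))|\,d\tau\Bigr\|_p
 \leq Cj^5\lambda^{-c/p}\|f\|_p.
\]
Together with the bound for $\mathcal E$, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curves}]
Let $\kappa$ be $Q$-doubling, and let $f\geq0$ be smooth with compact support.
For $2^{-k}\leq r\leq2^{1-k}$, split $f$ into $\sum_{j\geq1}P_{k+j}f$ and a
low-frequency part.  The average of the low-frequency part is at most a constant
times the Hardy--Littlewood maximal function of $f$.  For each $j$,
Lemma~\ref{lem:frequency} and scaling give
\[
 \Bigl\|\sup_{k\in\Z}\ \sup_{2^{-k}\leq r\leq2^{1-k}}|\cA_rP_{k+j}f|\Bigr\|_p^p
 \leq C2^{-cjp}\sum_k\|P_{k+j}f\|_p^p
 \leq C2^{-cjp}\|f\|_p^p.
\]
The last inequality follows by interpolating between $L^2$ and $L^\infty$.  Take
$p$th roots and sum over $j$.  This proves that $M_\varphi$ is bounded.  By
monotone convergence, the bound extends to all nonnegative lower semicontinuous
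functions.

Suppose that $B$ contains a copy of $\gamma(U)$ around each point of $S$.  If
$W\supset B$ is open, then $M_\varphi1_W=1$ on $S$.  Thus the outer measure of
$S$ is at most $C|W|$, and $S$ is null whenever $B$ is.

Each $\varphi_I$ has $Q$-doubling curvature and is already in normalized
position, with $\gamma(0)=(0,2)$.  So the norms of the operators
$M_{\varphi_I}$ are uniformly bounded.

Conversely, suppose that $\kappa$ is not doubling.  For every $\varepsilon>0$,
there is an interval $I$ with one half of $\kappa$-measure at most
$\varepsilon\kappa(I)$.  On the corresponding half of $[0,1]$,
\[
 |\varphi_I(u)-su-e|\leq\varepsilon.
\]
Here $(s,e)=(0,2)$ for the left half and $(s,e)=(1,\varphi_I(1)-1)$ for the
right half.  In both cases $1\leq e\leq2$.  Let
\[
 W=\{y:|y_1|<4,\ |y_2-sy_1|<3\varepsilon\}.
\]
If $0\leq x_1\leq1$ and $r=(sx_1-x_2)/e\in[1,2]$, then $x+r(u,\varphi_I(u))\in W$
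for all $u$ in that half.  Hence $M_{\varphi_I}1_W\geq1/2$ on a set of area at
least $1$, while $|W|=48\varepsilon$.  The norms are therefore unbounded for
every $p<\infty$.
\end{proof}

\section{The upper bound}

We place the center of a thin Cantor set so that the choice of radius can
produce any residue modulo a large power of the base.

\begin{proposition}\label{prop:upper}
For each integer $k\geq1$, there is a self-similar Cantor set $T\subset(0,2)$
with
\[
 F_T(N)\leq C_k\frac N{(\log N)^{k/4}}\qquad(N\geq2).
\]
\end{proposition}

\begin{proof}
Work in base $M=(k+1)^2$.  Define $\theta\in(0,1)$ by listing its digits.  For
$\ell=1,2,\ldots$, write down every word of length $\ell$, with $k\ell$ zeros
before it and $k\ell$ zeros after it.  The words of length at most $\ell$ use
$I_\ell\leq C_k\ell M^\ell$ digits.  Let
\[
 E=\Bigl\{\sum_{i\geq1}e_iM^{-i}:e_i\in\{0,1\}\Bigr\},\qquad T=\theta+E.
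\]

We may assume that $N\geq M^{I_1}$.  Let $\ell$ be the largest integer with
$M^{I_\ell}\leq N$, and put $m=k\ell$.  Take the centers $x=1,\ldots,N$.  For
each $x$, write
\[
 -x\equiv v_1+\cdots+v_k\pmod{M^m},
\]
where the nonzero digits of $v_s$ lie in the $s$th block of $\ell$ consecutive
places.  The $m$-digit word of $v_s$ occurs in $\theta$ and ends at some
position $i_s\leq I_\ell$.  Thus
$\lfloor M^{i_s}\theta\rfloor\equiv v_s\pmod{M^m}$.  Set
\[
 r_x=M^{i_1}+\cdots+M^{i_k}\leq kN.
\]

Let $y\in E$.  Each integer $\lfloor M^{i_s}y\rfloor$ has digits in $\{0,1\}$,
so their sum has digits in $\{0,\ldots,k\}$.  The fractional parts of the $2k$
numbers $M^{i_s}\theta$ and $M^{i_s}y$ have sum less than $2k$.  Hence
\[
 \lfloor x+r_x(\theta+y)\rfloor\equiv d+d'\pmod{M^m},
\]
where $d$ has $m$ digits from $\{0,\ldots,k\}$ and $0\leq d'<2k$.  There are at
most $2k(k+1)^m=2kM^{m/2}$ such residues.

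Let $B$ consist of the integers in $[1,(2k+1)N]$ with these residues.  Since
$M^m\leq N$,
\[
 |B|\leq C_kNM^{-k\ell/2}.
\]
The choice of $\ell$ gives $\log N\leq I_{\ell+1}\log M\leq C_kM^{2\ell}$, and
the bound follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
The lower bound is Proposition~\ref{prop:lower}.  For the upper bound, take
$k\geq4\alpha$ in Proposition~\ref{prop:upper}.
\end{proof}

\section{Remarks and related work}

Theorem~\ref{thm:curves} also applies to any convex graph whose second
derivative is positive on a set of positive measure.  A convex function agrees
with a $C^2$ function outside a set of arbitrarily small measure
\cite{Alberti1994}.  So the graph shares a set of positive length with a $C^2$
arc of positive curvature, and the maximal bound for that arc gives the
conclusion about null sets.  Consequently, that conclusion can fail for a convex
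curve only if its curvature is singular and is doubling on no subarc.

We have not determined the best $p$ in Theorem~\ref{thm:curves}, or the best
power of the logarithm for a given pattern.  Keleti asks whether a null set can
contain a copy of the symmetric middle-thirds Cantor set around every point
\cite[Section~3]{Keleti2017}.  We do not settle this.
Theorem~\ref{thm:lattice} gives the discrete bound for that set up to a power of
$\log N$, and Proposition~\ref{prop:upper} shows that diffuseness alone cannot
remove this loss.

{\L}aba and Pramanik \cite{LabaPramanik2011} and Shmerkin and Suomala
\cite{ShmerkinSuomala} prove maximal bounds for random Cantor measures.  Hochman
proves a gain in dimension for unions of porous sets \cite{Hochman2017}.
M\'ath\'e constructs Cantor sets of positive dimension whose copies around all
points fit in a set of dimension less than $1$; see
\cite[Section~3]{Keleti2017}.  Pramanik, Yang, and Zahl prove a Wolff-type
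maximal bound for families of $C^2$ curves \cite{PramanikYangZahl}.

Several ideas above have earlier sources.  Conditions (D1)--(D3) are an affine
variant of hyperplane diffuseness \cite{BFKRW2012} and of friendly measures
\cite{KLW2004}.  Deriving invariance from independence and a shear recalls the
high entropy method \cite{EinsiedlerKatok2003} and Hochman's inverse theorem
\cite{Hochman2014}.  Lemma~\ref{lem:bilinear} is close in spirit to Christ's
convolution inequality for Cantor measures \cite{Christ1985}, and its proof uses
the duality between entropy and norm inequalities \cite{CarlenCordero2009}.
Lemma~\ref{lem:broad} is a form of the Bourgain--Guth decomposition
\cite{BourgainGuth2011}.  Mockenhaupt, Seeger, and Sogge derive the circular
maximal theorem from an angular decomposition and a Nikodym-type bound
\cite{MSS1992}, and Lemma~\ref{lem:frequency} follows that general plan.

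\end{document}
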